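# The effective size of a high-dimensional jump: efficient change-point inference down to the detection boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately one can locate a change in the mean of a high-dimensional Gaussian sequence. For every jump vector, the problem is asymptotically the classical one-dimensional problem with an explicit effective jump size, given by a relative Fisher information. One tuning-free estimator attains the resulting efficiency bound, including its constant. No sparsity is assumed, and the signal may lie within a polylogarithmic factor of the detection threshold, measured in Kullback–Leibler divergence. We also give a confidence set that is valid for all sample sizes and all parameters and has diameter of optimal order. For sparse jumps we obtain the phase diagram of the minimax localization error. It contains a region where the change is detectable but the usual rate $\|\theta\|^{-2}$ is unattainable by a power of the dimension.

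## 1. The problem and previous results

Let $n,p\ge2$. We observe

$$Y_t=\mu+\theta\,\mathbf 1\{t\le\tau\}+\varepsilon_t,\qquad t=1,\dots,n,$$

with independent $\varepsilon_t\sim N(0,I_p)$. The vectors $\mu,\theta\in\mathbb R^p$ and the location $\tau\in\{1,\dots,n-1\}$ are unknown. Write

$$\xi=\|\theta\|,\quad s=\|\theta\|_0,\quad m_t=\frac{t(n-t)}n,\quad m=m_\tau,\quad \mathcal E=m\xi^2,\quad L=\log(np).$$

Let $W$ be a two-sided Brownian motion, and put

$$H(x)=W(x)-\frac{|x|}2,\qquad \hat x=\arg\max H,\qquad \bar x=\frac{\int xe^{H(x)}dx}{\int e^{H(x)}dx}.$$

Suppose the means are known, $\xi\to0$ and $\mathcal E\to\infty$. After multiplication by $\xi^2$, the error of the maximum likelihood estimator of $\tau$ converges in law to $\hat x$. The error of the posterior mean, which is efficient, converges to $\bar x$ [10]. The second moments are $\mathbb E\hat x^2=26$ and $\mathbb E\bar x^2=16\zeta(3)$; see [20].

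Kaul, Jandhyala and Fotopoulos [13] asked what remains of this theory in high dimensions when the jump is close to undetectable. The best previous results known to us are the following.

* **Detection.** Up to iterated logarithms of $n$, an $s$-sparse change is detectable when $\mathcal E$ exceeds a multiple of $s\log(1+\sqrt p/s)$, and this order is necessary [6, 17].
* **Sparse limit laws.** The limit $\hat x$ with scale $\xi^2$ holds if $\mathcal E\gg s^2L^2$ [13]. See [14, 15] for extensions. In [14] it is suggested that such a condition may be inherent to the rate $\xi^{-2}$.
* **Dense limit laws.** Least squares has limit laws with scale $\xi^2$ under conditions requiring $\mathcal E\gg p$ [1, 3]. For fixed $\tau/n$ and $\sqrt{p\log n}\ll\mathcal E\ll p$, Wang and Shao [24] give an estimator with scale $\xi^2\mathcal E/p$. A related dimension-dependent rate appears in [7].
* **Sparse localization rates.** For $m\asymp n$, Wang and Samworth [25] obtain error $\xi^{-2}\log\log n$ when $\mathcal E\ge Cs\log(p\log n)$. They also prove a lower bound of order $\xi^{-2}$. Closer to the detection threshold, the upper bounds of [18, 19] are $\xi^{-2}$ times that threshold, up to logarithms.

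Near the boundary, the last bounds leave a gap of order $\min(s,\sqrt p)$. We close this gap, and determine the limit law and the efficiency bound for each individual jump vector.

## 2. Results

### The effective jump

For $a\in\mathbb R^p$, with $\varphi$ the standard normal density, define

$$f_a(x)=\frac1p\sum_{j=1}^p\varphi(x-a_j),\qquad h_a(x)=x+\frac{f_a'(x)}{f_a(x)},\qquad J(a)=p\int h_a^2f_a .$$

Thus $J(a)/p$ is the Fisher information of $f_a$ relative to $\varphi$.

Let $A$ be a uniformly chosen entry of $a$, and let $g\sim N(0,1)$ be independent of it. Then $h_a(x)=\mathbb E[A\mid A+g=x]$. Consequently

$$J(a)=\|a\|^2-\inf_{h:\mathbb R\to\mathbb R}\sum_j\mathbb E\big(h(a_j+g)-a_j\big)^2. \tag{1}$$

In the change-point model, set

$$a=\sqrt m\,\theta,\qquad J=J(a),\qquad \boxed{\kappa=J/m}.$$

The number $\kappa\le\xi^2$ is the *effective squared jump*. Limits are taken along an arbitrary sequence of $(n,p,\mu,\theta,\tau)$, under the single assumption

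$$J/L^{10}\to\infty. \tag{A}$$

Let $\mathbb P_t$ be the law of the data when the change is at $t$, the jump is a uniformly random permutation $\theta^\pi$ of $\theta$, and $\mu=-t\theta^\pi/n$. The family $(\mathbb P_t)$ describes an oracle who knows the entries of $\theta$ but not their order.

Section 4 shows that (A) holds whenever the Kullback–Leibler divergence of $\mathbb P_\tau$ from pure noise is $\gg L^{10}$. Consistent detection, even by this oracle with $\tau$ known, requires that divergence to tend to infinity.

### Estimation

Define the CUSUM vectors and the nonparametric mixture log-likelihood ratio [16]:

$$Z_t=\sqrt{m_t}\,(\bar Y_{1:t}-\bar Y_{t+1:n}),\qquad F(z)=\max_G\sum_{j=1}^p\log\int e^{bz_j-b^2/2}\,G(db).$$

The maximum is over all probability measures on $\mathbb R$. It is a convex optimization problem with no tuning parameter. Set

$$\hat\tau\in\arg\max_tF(Z_t),\qquad \bar\tau=\frac{\sum_tt\,e^{F(Z_t)}}{\sum_te^{F(Z_t)}} .$$

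**Theorem 1 (limit laws).** Assume (A).

(a) If $\kappa\to0$, then $\kappa(\hat\tau-\tau)\Rightarrow\hat x$ and $\kappa(\bar\tau-\tau)\Rightarrow\bar x$. Moreover, for $y>0$,
$$\mathbb P\{F(Z_{\hat\tau})-F(Z_\tau)\le y\}\to(1-e^{-y})^2 .$$

(b) If $\kappa\to\kappa_0\in(0,\infty)$, then $\hat\tau-\tau\Rightarrow\arg\max_{i\in\mathbb Z}H(\kappa_0i)$.

(c) If $\kappa\to\infty$, then $\mathbb P(\hat\tau=\tau)\to1$.

Let $\mathcal T_K=\{t:\kappa|t-\tau|\le K\}$.

**Theorem 2 (optimality for every jump vector).** Assume (A).

(a) For fixed $K$ and any sequence $t\in\mathcal T_K$, under $\mathbb P_\tau$,
$$\log\frac{d\mathbb P_t}{d\mathbb P_\tau}=F(Z_t)-F(Z_\tau)+o_P(1).$$

(b) If $\kappa=O(1)$ and $\tau'=\tau+\lceil1/\kappa\rceil$, then
$$\liminf\ \inf_{\tilde\tau}\max_{t\in\{\tau,\tau'\}}\mathbb P_t\{|\tilde\tau-t|\ge1/(2\kappa)\}>0 .$$

(c) If $\kappa\to0$, then
$$\lim_{K\to\infty}\liminf\ \inf_{\tilde\tau}\max_{t\in\mathcal T_K}\mathbb E_t\big[\kappa^2(\tilde\tau-t)^2\wedge4K^2\big]=16\zeta(3),$$
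and $\bar\tau$ attains this value. Furthermore, no confidence set with a fixed positive coverage level under every $\mathbb P_t$ has cardinality $o_P(1/\kappa)$ under $\mathbb P_\tau$.

The infima range over all estimators, including those that use the entries of $\theta$. For procedures invariant under translation and relabelling of coordinates, the lower bounds hold at $\theta$ itself.

### Confidence sets

Put $u_t=\frac12\log\frac t{n-t}$. Let $Z^0$ be the CUSUM process of an independent pure-noise sample. For $\alpha\in(0,1)$ define

$$\mathsf p_t=\mathbb P\Big\{\max_iF\big(Z_i^0+e^{-|u_i-u_t|}(Z_t-Z_t^0)\big)\ge\max_iF(Z_i)\,\Big|\,Y\Big\},\qquad \mathcal C_\alpha=\{t:\mathsf p_t>\alpha\}.$$

**Theorem 3.** For all $n,p,\mu,\theta,\tau$,
$$\mathbb P(\tau\in\mathcal C_\alpha)\ge1-\alpha .$$
The set $\mathcal C_\alpha$ always contains $\hat\tau$. Under (A), $\max_{t\in\mathcal C_\alpha}|t-\tau|=O_P(1/\kappa)$.

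### The sparse phase diagram

Define
$$J^*=\inf\{J(a):\|a\|_0\le s,\ \|a\|^2=\mathcal E\},\qquad
\omega(r)=\begin{cases}1-2r,&0<r\le1/3,\\ (1-r)^2/(4r),&1/3\le r\le1.\end{cases}$$

**Theorem 4.**

(a) For $2\le s\le p$,
$$\max\Big\{\frac{\mathcal E^2}{\mathcal E+p},\ \mathcal E-2s\log\frac{ep}s\Big\}\le J^*\le\min\Big\{\mathcal E,\ e^{3\mathcal E/s}\frac{\mathcal E^2}p\Big\}.$$

(b) Suppose $s\to\infty$, $s/p\to0$ and $\mathcal E\sim2rs\log(p/s)$ with $r>0$ fixed. Then $J^*/\mathcal E\to(1-1/r)_+$. If $r\le1$, then $J^*/\mathcal E=(s/p)^{\omega(r)+o(1)}$.

(c) For an integer $1\le\Delta\le n/3$, consider the class
$$\|\theta\|_0\le s,\qquad \|\theta\|\ge\xi,\qquad \Delta\le\tau\le n-\Delta .$$
Put $\mathcal E=m_\Delta\xi^2$ and $\kappa^*=\xi^2J^*/\mathcal E$, and assume $J^*/L^{10}\to\infty$. Then $\hat\tau-\tau=O_P(1/\kappa^*)$ uniformly over the class. If $\kappa^*=O(1)$, no estimator has error $o_P(1/\kappa^*)$ uniformly over the class.

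Under these assumptions the minimax error is as follows.

| Signal | $1/\kappa^*$ |
|---|---|
| $\mathcal E=O(s)$ | $\asymp\xi^{-2}\,p/\mathcal E$ |
| $\mathcal E\sim2rs\log(p/s)$, $r\le1/3$ | $\xi^{-2}(p/s)^{1-2r+o(1)}$ |
| $\mathcal E\sim2rs\log(p/s)$, $1/3\le r\le1$ | $\xi^{-2}(p/s)^{(1-r)^2/(4r)+o(1)}$ |
| $\mathcal E\sim2rs\log(p/s)$, $r>1$ | $\sim\xi^{-2}\,r/(r-1)$ |
| $\mathcal E\gg s\log(ep/s)$ | $\sim\xi^{-2}$ |

Thus, for bounded $\xi$, **the rate $\xi^{-2}$ has a sharp threshold at $\mathcal E=2s\log(p/s)$.**

For example, take $s\sim\sqrt p$, $\mathcal E\sim\frac12\sqrt p\log p$ and $\log n=p^{o(1)}$. The minimax error is then $\xi^{-2}p^{1/16+o(1)}$.

More generally, let $s=p^{1-\beta+o(1)}$ with $\beta\in(1/2,1)$, and let $r\le1$. Then $J^*=p^{1-\beta-\beta\omega(r)+o(1)}$. The exponent is positive exactly when

$$r\beta>\begin{cases}\beta-1/2,&\beta\le3/4,\\(1-\sqrt{1-\beta})^2,&\beta>3/4.\end{cases}$$

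This is the Ingster–Donoho–Jin detection boundary [4, 11]. So when $\log n=p^{o(1)}$, our theorems cover the whole interior of the detectable region, with its sharp constant.

For polylogarithmic $s$, assumption (A) can be stronger than the condition of [13]. The following simple complement covers that case.

**Proposition 5.** If $np\to\infty$ and $\mathcal E/(sL)\to\infty$, the conclusions of Theorem 1 hold with $\kappa$ replaced by $\xi^2$ and $F$ replaced by $F^\circ(z)=\frac12\sum_j(|z_j|-2\sqrt L)_+^2$.

### Scope and method

We treat one change and isotropic Gaussian noise of known variance. The upper bounds in [13, 14, 24] allow more general noise. The exponent 10 in (A) is not optimized.

The main observation is that the set of mixing distributions is closed under dilation. This makes $e^F$ subharmonic for the Ornstein–Uhlenbeck flow, so the cost of refitting $G$ at every $t$ is an increasing process. A bound on its expectation then controls its whole path. That expectation is controlled by an empirical Bayes regret.

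Mixture likelihood ratios for detecting common changes appear in [23]. Conditional confidence sets for a change point go back to [22, 26]. Lemma 7 is in the spirit of the comparisons between permutation mixtures and product mixtures in [8, 9].

## 3. Preliminaries

The letters $c,C$ denote positive absolute constants, and $\gamma$ denotes standard Gaussian measure. Scalar functions act on vectors coordinatewise.

### The CUSUM process

Put $v_t=u_t-u_\tau$. Direct calculation gives
$$\mathbb EZ_t=e^{-|v_t|}a,\qquad \operatorname{Cov}(Z_i,Z_t)=e^{-|u_i-u_t|}I_p .$$

Our statistics are symmetric in the coordinates, so we may replace $a$ by a uniformly random permutation $a^\pi$. We may then write

$$Z_t=X_{v_t},\qquad X_v=e^{-|v|}a^\pi+U_v ,$$

where $U$ is an independent stationary Ornstein–Uhlenbeck process.

Both $(X_v)_{v\ge0}$ and $(X_{-v})_{v\ge0}$ solve $dX=-X\,dv+\sqrt2\,dB$. Their driving Brownian motions are independent of each other and of $(\pi,X_0)$. The generator is $\mathcal L=\sum_j\partial_j^2-x\cdot\nabla$. We give arguments for $v\ge0$; the other side is identical.

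Since $du_t/dt=1/(2m_t)$ and $|m_t-m|\le|t-\tau|$,

$$c\min\Big\{\frac{|t-\tau|}m,1\Big\}\le|v_t|\le L,\qquad v_t\sim\frac{t-\tau}{2m}\quad\text{if }|t-\tau|=o(m). \tag{2}$$

On $\mathcal T_K$ we have $|t-\tau|\le Km/J=o(m)$.

### Information identities

For a finitely supported probability measure $\nu$ on $\mathbb R^d$ and $v\in\mathbb R$, let

$$\Lambda_v(x)=\int e^{e^{-v}b\cdot x-e^{-2v}\|b\|^2/2}\nu(db),\qquad \Psi_v=\log\Lambda_v,$$
$$P_v=\Lambda_v\gamma,\qquad I_v=\int\|\nabla\Psi_v\|^2dP_v .$$

Here $\nabla\Psi_v$ and $\nabla^2\Psi_v\succeq0$ are the posterior mean and covariance of $e^{-v}b$. Differentiation gives $\partial_v\Psi_v=\mathcal L\Psi_v+\|\nabla\Psi_v\|^2$. The de Bruijn and Bakry–Émery identities [2] state that

$$-\frac d{dv}\mathrm{KL}(P_v\|\gamma)=I_v,\qquad -\tfrac12I_v'=I_v+\int\|\nabla^2\Psi_v\|_{\rm HS}^2\,dP_v. \tag{3}$$

If $q_v$ is the Lebesgue density of $P_v$, then $\partial_v\Psi_v=\operatorname{div}(q_v\nabla\Psi_v)/q_v$. Two integrations by parts give

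$$\int(\partial_v\Psi_v)^2dP_v=\int\Big[\|\nabla^2\Psi_v\|_{\rm HS}^2+\nabla\Psi_v^\top(\mathrm{Id}-\nabla^2\Psi_v)\nabla\Psi_v\Big]dP_v\le-\tfrac12I_v'. \tag{4}$$

We use two choices of $\nu$.

* The empirical distribution of the entries of $a$. Here $pI_v=J_v:=J(e^{-v}a)$. Write $f_v,h_v$ for $f_{e^{-v}a},h_{e^{-v}a}$.
* The law of $a^\pi$. From now on $\Lambda_v,\Psi_v,P_v$ refer to this choice. Write $b_v=\nabla\Psi_v$ and $\tilde J_v=I_v$.

By (3), both $e^{2v}J_v$ and $e^{2v}\tilde J_v$ are nonincreasing.

### The empirical Bayes bound

The function $F$ is convex and satisfies $0\le F(z)\le\|z\|^2/2$. It is therefore differentiable almost everywhere, with $\|\nabla F(z)\|\le2\|z\|$.

Let $\hat G$ be a maximizer at $z$, and put $\hat f=\hat G*\varphi$. The log-likelihood ratio of $\hat G$ touches $F$ from below at $z$. Hence, at points of differentiability,
$$\partial_jF(z)=z_j+\hat f'(z_j)/\hat f(z_j).$$
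This is the empirical Bayes estimator of Jiang and Zhang [12].

We use the following case of Saha and Guntuboyina [21, Theorem 3.1]. *Let $p\ge2$, let the entries of a deterministic $a\in\mathbb R^p$ lie in a compact set $S\subset\mathbb R$, and let $X\sim N(a,I_p)$. Then*
$$\mathbb E\|\nabla F(X)-h_a(X)\|^2\le C\,\mathrm{Leb}\{x:\operatorname{dist}(x,S)\le1\}\,(\log p)^5 .$$
In their notation this is $d=1$ and $M=\sqrt{10\log p}$.

Let $k(a)$ be the number of distinct integers among $\lfloor a_1\rfloor,\dots,\lfloor a_p\rfloor$. Taking $S=\{a_1,\dots,a_p\}$ gives

$$\mathbb E\|\nabla F(X)-h_a(X)\|^2\le CL^5k(a). \tag{5}$$

## 4. Estimates in terms of $J$

Lemmas 6 and 7 do not use (A).

**Lemma 6.** For every $a\in\mathbb R^p$, with $J=J(a)$, $h=h_a$ and $X\sim N(a,I_p)$,

$$k(a)\le C(\sqrt L+J^{1/3}),\qquad p\int h'^2f_a\le C(LJ+\sqrt J),\qquad \operatorname{Var}\|h(X)\|^2\le C(L^2J+\sqrt J).$$

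*Proof.* Condition on $A+g=x$, and put $y(x)=x-h(x)=-f_a'(x)/f_a(x)$. Then
$$y=\mathbb E[g\mid x],\qquad h'=\operatorname{Var}(A\mid x)=\operatorname{Var}(g\mid x),\qquad h''=\mathbb E[(A-h)^3\mid x].$$

We have $\mathbb E[e^{g^2/2}\mid x]=(\sqrt{2\pi}f_a(x))^{-1}$ and $f_a(x)\ge\varphi(x-a_j)/p$. Jensen's inequality gives $y(x)^2\le2L+(x-a_j)^2$ for every $j$. Thus $\mathbb E(h(X_j)-a_j)^2\le9L$, and so $\mathbb Eh(X_j)^2\ge a_j^2/4$ whenever $|a_j|\ge6\sqrt L$.

Since $J=\sum_j\mathbb Eh(X_j)^2$, at most $4J^{1/3}$ entries exceed $6\sqrt L+J^{1/3}$ in absolute value. This proves the first bound.

In the rest of the proof, $\|\cdot\|_q$ is the $L^q$ norm under the law of $(A,g)$. By conditional Jensen, each of $y$, $\sqrt{h'}$ and $A-h=y-g$ has $L^q$ norm at most $2\sqrt q$ for $q\ge2$. Each therefore exceeds $R=8e\sqrt L$ in absolute value with probability at most $p^{-16}$. Split at level $R$, and use Hölder's inequality and $|h|\le\|a\|$. This gives

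$$\max\{\|yh'\|_2,\|h''\|_2\}\le R\|h'\|_2+Cp^{-4},\qquad \|hh'\|_2\le R^2\|h\|_2+C\|a\|p^{-4}.$$

Integration by parts yields
$$\|h'\|_2^2=-\int h(h''-yh')f_a\le\|h\|_2\big(2R\|h'\|_2+Cp^{-4}\big).$$
Hence $\|h'\|_2^2\le4R^2\|h\|_2^2+Cp^{-4}\|h\|_2$. As $p\|h\|_2^2=J$, the second bound follows.

Optimizing over linear functions in (1) gives

$$J\ge\frac{\|a\|^4}{\|a\|^2+p},\qquad\text{and hence}\qquad\|a\|^2\le J+\sqrt{pJ}. \tag{6}$$

The Gaussian Poincaré inequality now gives $\operatorname{Var}\|h(X)\|^2\le4p\|hh'\|_2^2\le C(L^2J+\sqrt J)$. ∎

**Lemma 7.** Let $D_v=\mathrm{KL}(P_v\|f_v^{\otimes p})$. For all $v\in\mathbb R$,
$$D_v\le CL(\sqrt L+J_v^{1/3}),\qquad -D_v'=\tilde J_v-J_v=\int\|b_v-h_v\|^2dP_v .$$

*Proof.* For the inequality it suffices to take $v=0$. Given $\pi(1),\dots,\pi(i-1)$, the $i$th coordinate of $X_0$ is independent of the earlier coordinates. Its conditional density $\bar f_i$ is the average of $\varphi(\cdot-a_j)$ over a uniformly random set of $r=p-i+1$ indices. The variance formula for sampling without replacement gives

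$$\mathbb E\big(\bar f_i(x)-f_a(x)\big)^2\le\frac1{rp}\sum_j\varphi(x-a_j)^2\le\frac{f_a(x)}r\max_j\varphi(x-a_j).$$

By the chain rule, convexity and $\mathrm{KL}\le\chi^2$,

$$D_0\le\sum_i\mathbb E\,\mathrm{KL}(\bar f_i\|f_a)\le\sum_{r=1}^p\frac1r\int\max_j\varphi(x-a_j)\,dx\le2(1+\log p)\,k(a).$$

Now apply Lemma 6.

Every marginal of $P_v$ has density $f_v$, so $D_v=\mathrm{KL}(P_v\|\gamma)-p\,\mathrm{KL}(f_v\|\varphi)$. Thus (3) gives $-D_v'=\tilde J_v-J_v$. The last identity holds because $\mathbb E[b_{v,j}(X)\mid X_j]=h_v(X_j)$ for $X\sim P_v$. ∎

In particular,
$$\mathrm{KL}(P_0\|\gamma)=D_0+\int_0^\infty J_v\,dv\le C(J+L^{3/2}).$$
The likelihood ratio of $\mathbb P_\tau$ against pure noise is $\Lambda_0(Z_\tau)$. This proves the claim made after (A).

Now assume (A), so that eventually $L\le J^{1/10}$. Put
$$\rho=J^{5/6},\qquad \epsilon=J^{-1/30},\qquad \Gamma(v)=\int_0^vJ_w\,dw\le J/2 .$$

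By (3) and Lemma 6, $0\le-J_v'\le C(LJ_v+\sqrt{J_v})$. Grönwall's inequality gives $J_v\le CJ$ for $v\ge-1/L$. Therefore

$$|J_v'|\le CLJ\quad(v\ge-1/L),\qquad \Gamma(v)\ge cJ\min(v,1/L)\quad(v\ge0). \tag{7}$$

Let $v\ge-1/(2L)$ and $\eta=J^{-1/3}$. Monotonicity of $\tilde J$, Lemma 7 and (7) give

$$\tilde J_v\le\frac1\eta\int_{v-\eta}^v\tilde J_w\,dw\le J_{v-\eta}+\frac{D_{v-\eta}}\eta\le J_v+CLJ^{2/3}\le J_v+C\rho. \tag{8}$$

For $v\ge0$, with all functions evaluated at $X_v$, define
$$\delta_v=\mathbb E\|\nabla F-h_v\|^2+\mathbb E\|b_v-h_v\|^2+\big(\operatorname{Var}\|h_v\|^2\big)^{1/2}.$$

**Lemma 8.** Under (A), $\delta_v\le C\rho$ for all $v\ge0$, and
$$\int_0^V\big(\sqrt{\delta_vJ_v}+\delta_v\big)dv\le C\epsilon\,\Gamma(V)\qquad(0\le V\le2L).$$

*Proof.* The three terms of $\delta_v$ are bounded as follows.

* The first is at most $CL^5(\sqrt L+J_v^{1/3})$, by (5) and Lemma 6.
* The second is at most $C\rho$ by (8), and its integral is at most $D_0$ by Lemma 7.
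* The third is at most $C(L\sqrt{J_v}+J_v^{1/4})$, by Lemma 6.

Using $J_v\le e^{-2v}J$ and $L\le J^{1/10}$, we get both $\delta_v\le C\rho$ and $\int_0^{2L}\delta_v\,dv\le C\rho$. By (7),
$$\int_0^V\delta_v\,dv\le C\rho\min(V,1)\le C\frac{\rho L}J\Gamma(V)\le C\epsilon^2\Gamma(V).$$
Cauchy–Schwarz completes the proof. ∎

## 5. The profile likelihood is a Brownian motion with drift

Let $M_v=\sqrt2\int_0^v\nabla F(X_w)\cdot dB_w$. This is a square-integrable martingale, with $\langle M\rangle_v=2\int_0^v\|\nabla F(X_w)\|^2dw$.

**Lemma 9.** There is a continuous nondecreasing process $S$, with $S_0=0$, such that
$$F(X_v)-F(X_0)=M_v-\tfrac12\langle M\rangle_v+S_v .$$
Its expectation is
$$\mathbb ES_V=\int_0^V\mathbb E\big[\nabla F\cdot(\nabla F-b_v)\big](X_v)\,dv .$$

*Proof.* Let $T_w$ be the Ornstein–Uhlenbeck semigroup. It sends $e^{bz-b^2/2}$ to the same function with $b$ replaced by $e^{-w}b$. It therefore maps the family
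$$\ell_G(z)=\prod_j\int e^{bz_j-b^2/2}G(db)$$
onto itself. Hence
$$T_we^F\ge\sup_GT_w\ell_G=e^F .$$

By the semigroup property, $w\mapsto T_we^F$ is nondecreasing. For $w>0$ this function is finite and smooth, because $e^F\le e^{\|z\|^2/2}$ and the kernel has variance $1-e^{-2w}<1$. Thus $F_w=\log T_we^F$ satisfies
$$\mathcal LF_w+\|\nabla F_w\|^2=\partial_wF_w\ge0 .$$
Itô's formula gives the stated decomposition for $F_w$.

Each $F_w$ is convex, since mixtures of log-convex functions are log-convex. As $w\downarrow0$, $F_w\to F$ locally uniformly. Convexity then gives $\nabla F_w\to\nabla F$ almost everywhere and locally boundedly. Each $X_v$ has a density, so the stochastic integrals and their brackets converge in probability, uniformly on compact time intervals. A limit of nondecreasing processes is nondecreasing. This proves the decomposition.

Finally, the law of $U_v$ does not depend on $v$. Therefore
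$$\frac d{dv}\mathbb EF(X_v)=-\mathbb E[e^{-v}a^\pi\cdot\nabla F(X_v)]=-\mathbb E[b_v\cdot\nabla F](X_v).$$
Taking expectations in the decomposition gives the formula for $\mathbb ES_V$. ∎

**Proposition 10.** Assume (A). On an extension of the probability space there is a copy of $H$ such that, for each fixed $K$,

$$\max_{t\in\mathcal T_K}\big|F(Z_t)-F(Z_\tau)-H(\kappa(t-\tau))\big|=o_P(1). \tag{9}$$

There is also a random variable $\Xi=O_P(1)$ such that

$$F(X_v)-F(X_0)\le\Xi-cJ\min(|v|,1/L)\qquad\text{for all }|v|\le2L. \tag{10}$$

*Proof.* The process
$$N_v=S_v+\int_0^v\big|\|\nabla F(X_w)\|^2-J_w\big|\,dw$$
is nondecreasing. Recall that $\mathbb E\|h_v(X_v)\|^2=J_v$. By Cauchy–Schwarz,
$$\mathbb E[\nabla F\cdot(\nabla F-b_v)]+\mathbb E\big|\|\nabla F\|^2-J_v\big|\le C(\sqrt{\delta_vJ_v}+\delta_v).$$
Lemmas 8 and 9 give $\mathbb EN_V\le C\epsilon\Gamma(V)$ for $V\le2L$.

For $0\le i\le\lceil\log_2J\rceil$, let $V_i=\sup\{v\le2L:\Gamma(v)\le2^i\}$. Markov's inequality gives
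$$\mathbb P(N_{V_i}>2^{i-1}\sqrt\epsilon)\le C\sqrt\epsilon .$$
Since $\sqrt\epsilon\log J\to0$, with probability tending to one none of these events occurs. Monotonicity then gives $N_v\le\sqrt\epsilon(1+\Gamma(v))$ for all $v\le2L$. In particular, uniformly in $v\le 2L$,

$$|S_v|+\big|\tfrac12\langle M\rangle_v-\Gamma(v)\big|\le o_P(1)\,(1+\Gamma(v)). \tag{11}$$

By the Dambis–Dubins–Schwarz theorem, $M_v=W(\langle M\rangle_v)$ for a Brownian motion $W$. Conditionally on $X_0$, the two sides give independent standard Brownian motions. Together they form a two-sided Brownian motion. For $v\ge0$,
$$F(X_v)-F(X_0)=H(\langle M\rangle_v)+S_v .$$

By (2) and (7), $2\Gamma(|v_t|)=\kappa|t-\tau|+o(1)$ uniformly on $\mathcal T_K$. So (11) and the local uniform continuity of $H$ give (9).

Next, $H(x)\le\Xi'-|x|/4$, where $\Xi'=\sup_x(W(x)-|x|/4)$ is finite and has a fixed law. By (11), with probability tending to one,
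$$F(X_v)-F(X_0)\le\Xi'+1-\Gamma(|v|)/3\qquad\text{for all }|v|\le2L .$$
Together with (7), this gives (10). ∎

## 6. Upper bounds

**Proof of Theorem 1.** By (2) and (10), for all $t$,

$$F(Z_t)-F(Z_\tau)\le\Xi-c\min\{\kappa|t-\tau|,\ J/L\}. \tag{12}$$

Hence $\kappa(\hat\tau-\tau)=O_P(1)$, which proves (c).

The process $H$ tends to $-\infty$ at both ends. It almost surely has a unique maximizer on $\mathbb R$, and likewise on each fixed lattice. So (9) and (12) give the limits of $\hat\tau$ in (a) and (b).

In case (a) they also give $F(Z_{\hat\tau})-F(Z_\tau)\Rightarrow\max H$. This maximum is the larger of two independent standard exponential variables.

For $\bar\tau$, put $x_t=\kappa(t-\tau)$ and $w_t=e^{F(Z_t)-F(Z_\tau)}$. Then
$$\kappa(\bar\tau-\tau)=\frac{\kappa\sum_tx_tw_t}{\kappa\sum_tw_t}.$$
By (9), the sums restricted to $\mathcal T_K$ converge jointly in law to $\int_{-K}^Kxe^H$ and $\int_{-K}^Ke^H$. By (12),
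$$\kappa\sum_{t\notin\mathcal T_K}(1+|x_t|)w_t\le Ce^\Xi\big(e^{-cK}+n^2e^{-cJ/L}\big),$$
and $n^2e^{-cJ/L}\to0$. Let $K\to\infty$. ∎

**Proof of Theorem 3.** The residuals $Z_i-e^{-|u_i-u_\tau|}Z_\tau$ are independent of $Z_\tau$. Their joint law does not depend on $(\mu,\theta)$. So $\mathsf p_\tau$ is the conditional p-value of $\max_iF(Z_i)$ given $Z_\tau$, and $\mathbb P(\mathsf p_\tau\le\alpha)\le\alpha$. Taking $i=\hat\tau$ in the definition shows that $\mathsf p_{\hat\tau}=1$.

For the diameter, let $Q(z,y)$ be the probability that an Ornstein–Uhlenbeck process started at $z$ visits $\{F\ge y\}$ during $[0,L]$. A union bound over the two sides of $t$ gives
$$\mathsf p_t\le2Q(Z_t,F(Z_\tau)).$$

Let $\sigma$ be the smallest $v_t$ such that $\kappa(t-\tau)\ge K$ and $Q(X_{v_t},F(X_0))>\alpha/2$. Set $\sigma=\infty$ if there is none. This is a stopping time. It is finite whenever $\mathcal C_\alpha$ contains a point $t\ge\tau+K/\kappa$.

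If $\sigma$ is finite and $J\ge K$, then $cK/J\le\sigma\le L$ by (2). The Markov property at $\sigma$ gives
$$\frac\alpha2\,\mathbb P(\sigma<\infty)\le\mathbb P\{F(X_v)\ge F(X_0)\text{ for some }v\in[cK/J,\,2L]\}.$$
By (10), the limit superior of the right side tends to zero as $K\to\infty$. The same argument applies to the left of $\tau$. ∎

**Proof of Proposition 5.** With probability at least $1-np\,e^{-2L}\to1$, every coordinate of every $U_{v_t}$ is at most $2\sqrt L$ in absolute value. On this event the coordinates outside the support contribute nothing. We may therefore work in $\mathbb R^s$, where
$$\|\nabla F^\circ(z)-z\|\le2\sqrt{sL},\qquad 0\le\sum_j\partial_j^2F^\circ\le s,\qquad \sup_{|v|\le1}\|U_v\|=O_P(\sqrt s).$$

It follows that $\|\nabla F^\circ(X_v)\|^2$ and $-\mathcal LF^\circ(X_v)$ both equal $e^{-2v}\mathcal E(1+o_P(1))$, uniformly on $[0,1]$. Itô's formula gives the decomposition of Lemma 9 on $[0,1]$, except that $S$ need not be monotone. It also gives (11) directly, with $\Gamma(v)=\mathcal E(1-e^{-2v})/2$. The part of the proof of Proposition 10 that follows (11) thus applies on $|v|\le1$.

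If $|v_t|>1$, then on the event above,
$$F^\circ(Z_t)\le e^{-2}\mathcal E/2,\qquad F^\circ(Z_\tau)=(1-o(1))\mathcal E/2 .$$
Hence (9) and (12) hold with $\xi^2$ in place of $\kappa$ and $\mathcal E$ in place of $J/L$. Since $n^2e^{-c\mathcal E}\to0$, the proof of Theorem 1 applies. ∎

## 7. Proof of Theorem 2

**(a)** Under $\mathbb P_t$, given $\pi$, the mean of $Y_i$ is $\theta^\pi(\mathbf 1\{i\le t\}-t/n)$. Its likelihood ratio against pure noise is $\exp(\sqrt{m_t}\,\theta^\pi\cdot Z_t-m_t\xi^2/2)$. Averaging over $\pi$ gives

$$R_t:=\frac{d\mathbb P_t}{d\mathbb P_\tau}=\frac{\Lambda_{\beta_t}(Z_t)}{\Lambda_0(Z_\tau)},\qquad \beta_t=\tfrac12\log\frac m{m_t}.$$

We compare this with $R_t'=\Lambda_{|v_t|}(Z_t)/\Lambda_0(Z_\tau)$.

Let $V=K/J$. Eventually $|v_t|\le V$ and $|\beta_t|\le V$ on $\mathcal T_K$. By Cauchy–Schwarz, (4), (7) and (8),

$$\int_{-V}^V\!\int|\partial_v\Psi_v|\,dP_v\,dv\le\sqrt{V(\tilde J_{-V}-\tilde J_V)}\le C\sqrt{V(LJV+\rho)}\to0. \tag{13}$$

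Under pure noise $Z_t$ has law $\gamma$. Also $\partial_v\Lambda_v=\Lambda_v\partial_v\Psi_v$. So (13) implies

$$\max_{t\in\mathcal T_K}\mathbb E_\tau|R_t-R_t'|=\max_{t\in\mathcal T_K}\int|\Lambda_{\beta_t}-\Lambda_{|v_t|}|\,d\gamma\to0. \tag{14}$$

Itô's formula gives, with integrands evaluated at $X_w$,
$$\Psi_v(X_v)-\Psi_0(X_0)=\sqrt2\int_0^vb_w\cdot dB_w-\int_0^v\|b_w\|^2dw+2\int_0^v\partial_w\Psi_w\,dw .$$

Compare this with Lemma 9 on $[0,V]$, using $\mathbb E\|b_w-\nabla F\|^2\le C\rho$.

* By Doob's inequality, the supremum of the difference of the martingales has second moment at most $CV\rho\to0$.
* The integral $\int_0^V\mathbb E\big|\|b_w\|^2-\|\nabla F\|^2\big|dw$ is at most $CV\sqrt{\rho J}\to0$.
* We have $\mathbb ES_V\le C\epsilon K\to0$.
* The integral of $\partial_w\Psi_w$ is uniformly $o_P(1)$, by (13).

Therefore

$$\max_{t\in\mathcal T_K}\big|\log R_t'-F(Z_t)+F(Z_\tau)\big|=o_P(1). \tag{15}$$

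By (9), $\log R_t'=O_P(1)$. So (14) and (15) prove (a).

**(b)** If $\kappa(t-\tau)\to x$, then (a), (9) and bounded convergence give

$$\mathrm{TV}(\mathbb P_t,\mathbb P_\tau)=\mathbb E_\tau(1-R_t)_+\to\mathbb E(1-e^{H(x)})_+=2\Phi(\sqrt{|x|}/2)-1<1, \tag{16}$$

where $\Phi$ is the standard normal distribution function.

The point $\tau'$ is admissible because $\tau'-\tau=o(m)$. Also $\kappa(\tau'-\tau)$ is bounded. By Le Cam's two-point inequality, the infimum in (b) is at least $(1-\mathrm{TV}(\mathbb P_{\tau'},\mathbb P_\tau))/2$. Apply (16) along subsequences.

**(c)** Projecting an estimator onto $[\tau-K/\kappa,\tau+K/\kappa]$ does not increase its loss and makes the truncation inactive. So the minimax risk is at least the quadratic Bayes risk for the uniform prior on $\mathcal T_K$. The Bayes estimator is
$$\tau_K=\sum_{i\in\mathcal T_K}iR_i\Big/\sum_{i\in\mathcal T_K}R_i .$$

Let $t\in\mathcal T_K$ with $\kappa(t-\tau)\to x$. By (7), $J(\sqrt{m_t}\,\theta)=J_{\beta_t}\sim J$. So (A) holds with $t$ as the true location, and its effective squared jump is $(1+o(1))\kappa$. Applying (9), (14) and (15) at $t$ shows that, under $\mathbb P_t$,

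$$\kappa(\tau_K-t)\Rightarrow\bar x_{K,x}:=\frac{\int_{-K-x}^{K-x}ye^{H(y)}dy}{\int_{-K-x}^{K-x}e^{H(y)}dy}.$$

These variables are bounded by $2K$. Hence the normalized Bayes risk converges to $\frac12\int_{-1}^1\mathbb E\,\bar x_{K,Kz}^2\,dz$.

For $|z|<1$, $\bar x_{K,Kz}\to\bar x$ almost surely as $K\to\infty$. Fatou's lemma gives the lower bound $\mathbb E\bar x^2=16\zeta(3)$.

Theorem 1(a), applied along arbitrary sequences $t\in\mathcal T_K$, shows that the maximal risk of $\bar\tau$ converges to $\mathbb E(\bar x^2\wedge4K^2)$. This gives the matching upper bound.

Finally, let $\mathcal C$ have coverage $1-\alpha>0$. By (16), there is a small $K>0$ such that eventually $\mathbb P_\tau(t\in\mathcal C)\ge(1-\alpha)/2$ for all $t\in\mathcal T_K$. Thus $|\mathcal C\cap\mathcal T_K|/|\mathcal T_K|$ lies in $[0,1]$ and has mean at least $(1-\alpha)/2$. Since $|\mathcal T_K|\sim2K/\kappa$, the cardinality of $\mathcal C$ is not $o_P(1/\kappa)$. ∎

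## 8. Proof of Theorem 4

In this section put $\epsilon=s/p$ and $\lambda=\sqrt{2\log(1/\epsilon)}$. Let $\eta_\nu(x)=\operatorname{sign}(x)(|x|-\nu)_+$ be soft thresholding at level $\nu$. We use the standard bounds [5]
$$\mathbb E(\eta_\nu(x+g)-x)^2\le1+\nu^2,\qquad \mathbb E\eta_\nu(g)^2\le e^{-\nu^2/2}.$$

**(a)** The first lower bound is (6). Taking $h=\eta_\lambda$ in (1) gives $J(a)\ge\mathcal E-s(1+\lambda^2)-s$, which is the second. Formula (1) also gives $J^*\le\mathcal E$.

For the remaining bound, let $s'=2\lfloor s/2\rfloor$ and $b^2=\mathcal E/s'\le2\mathcal E/s$. Take $s'/2$ entries equal to $b$ and $s'/2$ equal to $-b$. Then
$$\ell(x):=\frac{f_a(x)}{\varphi(x)}=1-\frac{s'}p+\frac{s'}pe^{-b^2/2}\cosh(bx)\ge e^{-b^2/2}.$$
Therefore
$$J(a)=p\int\frac{\ell'^2}{\ell}\varphi\le e^{b^2/2}\frac{s'^2}pb^2\sinh(b^2)\le e^{3b^2/2}\frac{\mathcal E^2}p .$$

**(b), upper bounds.** Suppose at most a fraction $\epsilon\le1/2$ of the entries of $a$ equal $b>0$, and the rest vanish. For $0\le\vartheta\le1$,
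$$h_a(x)\le b\min\{1,2\epsilon e^{bx-b^2/2}\}\le2b\,\epsilon^\vartheta e^{\vartheta(bx-b^2/2)} .$$
Since $J(a)=\sum_ja_j\mathbb Eh_a(a_j+g)$, we obtain

$$J(a)/\|a\|^2\le2\epsilon^\vartheta e^{(\vartheta+\vartheta^2)b^2/2}. \tag{17}$$

If $b^2\sim r\lambda^2$ with $r\le1$, choose $\vartheta=\min\{1,(1-r)/(2r)\}$. The right side of (17) is then $\epsilon^{\omega(r)+o(1)}$. Taking $s$ entries with $b^2=\mathcal E/s$ proves the upper bound on $J^*/\mathcal E$ for $r\le1$.

For $r\ge1$, fix $r'\in(0,1)$. Take $s-1$ entries equal to $\sqrt{r'}\lambda$, and put the remaining squared norm in $a_1$. By (1) and (17),
$$J(a)\le a_1^2+J(a_2,\dots,a_p)=(1-r'/r+o(1))\,\mathcal E .$$
Let $r'\uparrow1$. Together with (a), this proves $J^*/\mathcal E\to(1-1/r)_+$.

**(b), lower bound for $r\le1$.** Let $\psi(x)=\mathbb E\eta_\nu(x+g)$. This function is odd. Its derivative $\psi'(x)=\mathbb P(|x+g|>\nu)$ increases on $[0,\infty)$, so $\psi(x)/x$ increases there too.

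For $\eta=\eta_\nu(x+g)$ we have $\eta^2\le x\eta+|\eta|(|g|-\nu)_+$. It follows that $\eta^2\le2x\eta+(|g|-\nu)_+^2$. Taking $h=w\eta_\nu$ in (1), with $0<w\le1/2$, therefore gives

$$J(a)\ge w\sum_ja_j\psi(a_j)-w^2p\,e^{-\nu^2/2}. \tag{18}$$

Fix $r'\in(0,r)$. Put $b=\sqrt{r'}\lambda$ and $\nu=\sqrt q\,\lambda$, where
$$\sqrt q=\begin{cases}2\sqrt{r'},&r'\le1/3,\\ (1+r')/(2\sqrt{r'}),&r'>1/3,\end{cases}\qquad d=(\sqrt q-\sqrt{r'})^2 .$$
Then $q>r'$, $d+1-q\ge0$, and $2d+1-q=\omega(r')$.

Let $a$ be any $s$-sparse vector with $\|a\|^2=\mathcal E$. Its entries with $|a_j|\ge b$ carry squared norm at least $\mathcal E-sb^2\sim(1-r'/r)\mathcal E$. Also
$$\psi(b)\ge\psi'(b-1)\ge\mathbb P(g>\nu-b+1)=\epsilon^{d+o(1)}.$$
Hence $\sum_ja_j\psi(a_j)\ge\mathcal E\epsilon^{d+o(1)}$, uniformly in $a$. Moreover $pe^{-\nu^2/2}=s\epsilon^{q-1}\le\mathcal E\epsilon^{q-1}$.

Choose $w=\epsilon^{d+1-q+\delta}$ with $\delta>0$ fixed. Then (18) gives
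$$J^*\ge\mathcal E\epsilon^{\omega(r')+\delta+o(1)} .$$
Let $\delta\downarrow0$ and $r'\uparrow r$.

**(c)** By (3), $J(ca)/c^2$ is nondecreasing in $c>0$. So every member of the class has $J\ge J^*$ and $\kappa\ge\kappa^*$. The upper bound follows from (12), which holds along every sequence of parameters in the class.

For the lower bound, choose an $s$-sparse $a$ with $\|a\|^2=\mathcal E$ and $J(a)\le2J^*$. Put $\theta=a/\sqrt{m_\Delta}$ and $\tau=\Delta$, so that $\kappa^*\le\kappa\le2\kappa^*$. Eventually $\tau'\le2\Delta\le n-\Delta$. Both laws in Theorem 2(b) are then mixtures of members of the class, and that theorem gives the result. ∎
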